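\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Tl}{T_{\mathrm{lin}}}

\title[Stable collision of co-rotating filaments]{Stable collision of co-rotating\\ almost parallel vortex filaments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the Klein--Majda--Damodaran model of almost parallel vortex filaments, pairs with circulations of the same sign were conjectured to exist globally in time. We disprove this for large data. Whenever two of the $N$ circulations have the same sign, there is an open set of regular initial data, with no symmetry, for which these two filaments collide in finite time. Their distance is asymptotic to $c_*\sqrt{T-t}\,|\log(T-t)|^{-3/2}$, with an explicit constant $c_*$ independent of the data, and their tangents become opposite at the collision point. When all circulations have the same sign, we also show that this is the generic collision in the limit of large amplitude.
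\end{abstract}

\maketitle

\section{Introduction}

The motion of $N\geq2$ thin vortex tubes that stay close to the vertical direction is described, following Klein, Majda and Damodaran \cite{KMD} and Zakharov \cite{Z}, by the system
\begin{equation}\label{KMD}
i\partial_t\Psi_j+\alpha_j\Gamma_j\partial_\sigma^2\Psi_j+\sum_{k\neq j}\Gamma_k\frac{\Psi_j-\Psi_k}{|\Psi_j-\Psi_k|^2}=0,\qquad 1\leq j\leq N.
\end{equation}
The $j$th filament is the curve $\sigma\mapsto(\Psi_j(t,\sigma),\sigma)\in\C\times\R$. It has circulation $\Gamma_j\neq0$ and core parameter $\alpha_j>0$, and we set $a_j=\alpha_j\Gamma_j$. The height $\sigma$ ranges over $\Sigma=\R$, in which case the filaments are parallel at infinity, or over $\Sigma=\R/2\pi\mathbb Z$. The periodic system with identical filaments was derived rigorously from the Gross--Pitaevskii equation by Jerrard and Smets \cite{JS}. A regular solution exists until two filaments touch, so the central question about \eqref{KMD} is whether they do, and how.

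For $N=2$, the linear analysis and the simulations of \cite{KMD} (see also \cite[Chapter 7]{MB}) suggested collapse when $\Gamma_1\Gamma_2<0$ and led to the conjecture of global existence when $\Gamma_1\Gamma_2>0$; see the introductions of \cite{BM,BFM1}. Kenig, Ponce and Vega \cite{KPV} proved global existence for small $H^1$ perturbations of two identical parallel filaments. Banica and Miot \cite{BM} proved it for symmetric perturbations of rotating polygons with small energy. For large periodic data and identical filaments, Lions and Majda \cite{LM} obtained global weak solutions, without deciding whether collisions take place.

Several special colliding solutions are known. The examples in \cite{BM,BM2} and \cite[\S2]{BFM1} rely on an exact reduction to the linear Schr\"odinger equation or to a collapse of point vortices, and they need circulations of both signs. The work closest to ours is that of Banica, Faou and Miot \cite{BFM2}, who constructed collisions at the self-similar rate for the anti-parallel pair and for polygons, the co-rotating pair included. Their solutions are symmetric and have a corner at $\sigma=0$ at all times, so that $\partial_\sigma^2\Psi_j$ already contains a Dirac mass before the collision. To our knowledge, it was not known whether smooth filaments with circulations of one sign can collide. We prove that they can, that the collision is stable, and that it follows a universal law which is not self-similar.

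\subsection{The collision of two co-rotating filaments}
Let $X^s=\C\oplus H^s(\R)$ if $\Sigma=\R$, and $X^s=H^s(\Sigma)$ in the periodic case. Our phase space is the open set
$$\mathcal O=\Big\{\Phi\in(X^3)^N:\ \inf_\Sigma|\Phi_j-\Phi_k|>0\ \text{ for all }j\neq k\Big\}.$$
The \emph{free evolution} of $\Phi\in\mathcal O$ is $\Phi_j(t)=e^{ia_jt\partial_\sigma^2}\Phi_j$; it is of class $C^1$ in $(t,\sigma)$. We call a zero of a difference $w=\Phi_j-\Phi_k$ \emph{nondegenerate} if $\im(\overline{\partial_\sigma w}\,\partial_tw)\neq0$ there. We say that $\Phi$ has a \emph{simple crossing} at $(T_0,\sigma_0)$ if the differences $\Phi_j-\Phi_k$, $j<k$, have altogether exactly one zero in $[0,T_0]\times\Sigma$, and if this zero is located at $(T_0,\sigma_0)$ and is nondegenerate.

Complex conjugation changes the sign of all circulations, so two circulations of the same sign may be assumed positive. For $\Gamma_1,\Gamma_2>0$ we set
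\begin{equation}\label{constants}
\beta=\frac{\Gamma_2}{\sqrt{a_1}}+\frac{\Gamma_1}{\sqrt{a_2}},\qquad \gamma=\frac{\Gamma_2}{a_1}+\frac{\Gamma_1}{a_2},\qquad c_*=\frac{\pi^{3/2}\beta}{\sqrt{2\gamma}}.
\end{equation}

\begin{theorem}\label{thm:main}
Let $N\geq2$ and $\Gamma_1,\Gamma_2>0$. Assume that $\Phi\in\mathcal O$ has a simple crossing of the filaments $1$ and $2$ at $(T_0,\sigma_0)$, and let $\eta>0$. There exist $A_0>0$ and a neighborhood $\mathcal U$ of $\Phi$ in $\mathcal O$ with the following property.

If $A\geq A_0$ and $\Psi(0)\in A\,\mathcal U$, then the solution of \eqref{KMD} has a finite lifespan $T$ and converges uniformly to a limit $\Psi(T)$ as $t\to T$. Moreover, there are $\sigma_*\in\Sigma$ and $\zeta_*\in\C$, with $|T-T_0|+|\sigma_*-\sigma_0|\leq\eta$ and $|\zeta_*|=1$, such that:
\begin{enumerate}
\item[(i)] $\Psi_1(T,\sigma_*)=\Psi_2(T,\sigma_*)$, and there is no other intersection at time $T$.
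\item[(ii)] As $t\to T$,
$$\min_{\sigma}|\Psi_1(t,\sigma)-\Psi_2(t,\sigma)|\sim c_*\frac{\sqrt{T-t}}{|\log(T-t)|^{3/2}}.$$
\item[(iii)] As $\sigma\to\sigma_*$,
$$\Psi_1(T,\sigma)-\Psi_2(T,\sigma)\sim\zeta_*(\sigma-\sigma_*)\sqrt{2\gamma\log\frac1{|\sigma-\sigma_*|}}.$$
\item[(iv)] At the height where the minimum in {\rm(ii)} is attained, the unit tangent vectors of the two filaments converge to $(\zeta_*,0)$ and $(-\zeta_*,0)$ respectively.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:open}
Assume that $N\geq3$, or that $N=2$ and $\Gamma_1\Gamma_2>0$. For all such circulations and all core parameters, there is a nonempty open subset of $\mathcal O$ whose elements lead to a collision in finite time. It contains $C^\infty$ data, which for $\Sigma=\R$ can be taken straight and parallel outside a compact set.
\end{corollary}

\begin{remark}
Take $N=2$ and $\alpha_j=\Gamma_j=1$, so that $c_*=\pi^{3/2}$. An explicit colliding solution starts from the two elliptic helices
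$$\Psi_1(0)=-\Psi_2(0)=A(1+p),\qquad p(\sigma)=\tfrac12\cos\sigma+2i\sin\sigma,$$
with $A$ large. Indeed, the free evolution of $1+p$ is $1+e^{-it}p$, and the ellipse $p$ cuts the unit circle transversally at four distinct points. This gives a simple crossing with $T_0=\arctan2$.

For the same parameters and any $\omega>0$, the function $\psi=\sqrt{\omega/2}\,(\Psi_1-\Psi_2)$ solves $i\partial_t\psi+\partial_\sigma^2\psi+\omega\psi/|\psi|^2=0$. This is the equation of the polygonal configurations in \cite{BM,BFM2}. Hence Theorem \ref{thm:main} also yields the simultaneous collision of any number of smooth identical filaments, stable within the class of polygonal configurations.
\end{remark}

The rate $\sqrt{T-t}$ is the one predicted by dimensional analysis and measured for reconnections in superfluid helium \cite{PFL}. Property (ii) shows that in \eqref{KMD} it can carry a logarithmic correction. Property (iv) is a rigorous instance of the tendency of vortex lines to become anti-parallel before they meet, observed numerically by Siggia \cite{S}. Our statements concern the model \eqref{KMD} only: the slopes become infinite, and we claim nothing about singularities of the Euler equations. We do not treat the pair with $\Gamma_1\Gamma_2<0$.

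\subsection{The case of generic large data}
Let $\Tl(\Phi)\in(0,+\infty]$ be the first time at which the free evolution of $\Phi\in\mathcal O$ has an intersection.

\begin{theorem}\label{thm:generic}
Assume that all circulations are positive. There is a dense open subset $\mathcal G$ of $\mathcal O$ such that, for $\Phi\in\mathcal G$, the lifespan of the solution of \eqref{KMD} with initial datum $A\Phi$ tends to $\Tl(\Phi)$ as $A\to+\infty$. If $\Phi\in\mathcal G$ and $\Tl(\Phi)<+\infty$, then for all large $A$ this solution ends in a collision satisfying {\rm(i)--(iv)}, up to a relabeling of the filaments.
\end{theorem}

In contrast with the $H^1$ result of \cite{KPV}, smallness in the uniform norm does not prevent collisions.

\begin{corollary}\label{cor:small}
Let $\Sigma=\R$ and assume that all circulations are positive. Let $z_1,\dots,z_N\in\C$ be distinct, $0\leq s<1/2$ and $\eta>0$. There exist $u_j\in C_c^\infty(\R)$ with $\|u_j\|_{L^\infty}+\|u_j\|_{H^s}\leq\eta$ such that the filaments issued from $z_j+u_j$ collide before time $\eta$.
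\end{corollary}

Let us describe the mechanism heuristically. Near the point of closest approach, $W=\Psi_1-\Psi_2$ almost solves $\partial_\sigma^2W+\gamma/\overline W=0$. This is the equation of a particle in an attractive logarithmic potential, with $\sigma$ as time. An orbit passing at a small distance $d$ from the origin reaches the speed $q\approx(2\gamma\log(1/d))^{1/2}$ and is deflected by an angle close to $\pi\gamma/q^2$. Seen from the larger scale $\sqrt{T-t}$, this deflection is a point force, which resists the collision but weakens as $d$ decreases. Its variation acts back on $d$ through the Schr\"odinger kernel, and we shall prove that
$$-\dot d(t)\approx-\dot d(0)+\beta\gamma\sqrt{\frac\pi2}\int_0^t\frac{-\dot d(s)}{q(s)^3d(s)}\,\frac{ds}{\sqrt{t-s}}.$$
If $d$ is used as the independent variable, the integral becomes a monotone operator of the speed $-\dot d$, homogeneous of degree $1/2$. This explains both the stability and the universal constant.

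Some of the tools have well-known antecedents. Volterra equations with this kernel govern Schr\"odinger equations with a point nonlinearity \cite{AT}. Coupling the law of a concentration scale with a higher-order energy estimate is a standard scheme for non-self-similar blow-up, see for instance \cite{RR}. The use of monotonicity together with sublinear homogeneity goes back to \cite{Kr}. No result of these works is needed below.

The paper is organized as follows. In Section \ref{sec:main} we prove Theorem \ref{thm:main} by a bootstrap argument based on four lemmas. Section \ref{sec:generic} contains the proofs of Theorem \ref{thm:generic} and of the corollaries. The four lemmas are proved in Section \ref{sec:est}.

\medskip
\textbf{Notation.} A prime stands for $\partial_\sigma$ and a dot for $d/dt$. The circle is identified with $(-\pi,\pi]$. We set $I=[-1,1]$ and fix a smooth function $\chi$ with values in $[0,1]$, supported in $I$ and equal to $1$ on $[-1/2,1/2]$.

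\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{A collision criterion}
After dividing $\Psi$ by $A$ and setting $\eps=A^{-2}$, the system reads
\begin{equation}\label{KMDe}
i\partial_t\Psi_j+a_j\Psi_j''+\eps\sum_{k\neq j}\frac{\Gamma_k}{\overline{\Psi}_j-\overline\Psi_k}=0.
\end{equation}
The nonlinearity is locally Lipschitz from $\mathcal O$ to $(X^3)^N$. Hence there is a unique maximal solution $\Psi\in C([0,T),\mathcal O)\cap C^1([0,T),(X^1)^N)$, which depends continuously on the datum and on $\eps\geq0$. For integers $s\geq1$ we have $\|1/w\|_{X^s}\leq C(1+\|w\|_{X^s})$, where $C$ depends only on $\inf|w|$ if $s=1$, and also on $s$ and $\|w\|_{L^\infty}$ otherwise. By Gronwall's lemma higher regularity persists, and $T$ can be finite only if the mutual distances are not bounded from below.

We use the notation
$$W=\Psi_1-\Psi_2,\quad v_j=\partial_t\Psi_j,\quad v=v_1-v_2,\quad D=\sum_{j=1}^N\|v_j'\|_{L^2},\quad \kappa=\eps\gamma,$$
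and $d(t)=\inf_\Sigma|W(t)|$. The first two equations of \eqref{KMDe} give
\begin{equation}\label{ODE}
W''+\frac{\kappa}{\overline W}=f,
\end{equation}
where
$$f=-i\Big(\frac{v_1}{a_1}-\frac{v_2}{a_2}\Big)-\eps\sum_{k\geq3}\Big(\frac{\Gamma_k/a_1}{\overline\Psi_1-\overline\Psi_k}-\frac{\Gamma_k/a_2}{\overline\Psi_2-\overline\Psi_k}\Big).$$

\begin{proposition}\label{prop}
Let $\Gamma_1,\Gamma_2>0$ and $M\geq1$. There exist $d_M,C_M>0$ such that the following holds whenever $0<\eps\leq d_0\leq d_M$. Let $\Psi$ be a maximal solution of \eqref{KMDe} which satisfies, at $t=0$:
\begin{enumerate}
\item[(H1)] $\sum_j\big(\|\Psi_j'\|_{L^2}+\|v_j\|_{L^\infty}\big)+D\leq M$;
\item[(H2)] $|W|\geq\min(|\sigma|,1)/M$ on $\Sigma$, and $|\Psi_j-\Psi_k|\geq1/M$ on $\Sigma$ for all the other pairs;
\item[(H3)] the minimum of $|W|$ equals $d_0$ and is attained at $\sigma=0$, and at this point $1/M\leq|W'|\leq M$ and $\partial_t|W|\leq-1/M$.
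\end{enumerate}
Then $T\leq C_Md_0$, $\Psi(t)$ converges uniformly as $t\to T$, and $\eps^{-1/2}\Psi$ satisfies {\rm(i)--(iv)} with $|\sigma_*|\leq C_Md_0$.
\end{proposition}

\subsection{The bootstrap framework}
We place ourselves under the assumptions of Proposition \ref{prop}. We shall choose first a large constant $K$, and then $d_M$ small in terms of $K$. The letter $C$ denotes constants that depend only on $M$ and on the parameters $N,\alpha_j,\Gamma_j$. \emph{The constants implied by $\lesssim$ and $O(\cdot)$ may in addition depend on $K$.} No constant depends on $\eps$ or $d_0$.

Let $q_0=|W'(0,0)|$. For $0<\rho\leq d_0$ we define
\begin{equation}\label{scales}
\begin{gathered}
Q=\Big(q_0^2+2\kappa\log\frac{d_0}\rho\Big)^{1/2},\qquad b=\sqrt{\frac\pi2}\,\frac{\beta\eps\kappa}{Q^3},\\
\mu=1+\frac{b^2}\rho,\qquad\lambda=\sqrt{\frac\rho\mu},\qquad\nu=\frac{\mu\lambda}Q,\qquad L=\log\frac1\nu.
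\end{gathered}
\end{equation}
When the distance is $\rho$, we expect a slope $Q$, a closing speed of order $\mu$ and a remaining time of order $\lambda^2$. The small parameter $\nu$ is the ratio of the inner length $\rho/Q$ to $\lambda$. Write $\ind F=d\log F/d\log\rho$. Since $\ind Q=-\kappa/Q^2$, we have for $d_M$ small
\begin{equation}\label{index}
\begin{gathered}
\ind Q\in[-\tfrac1{20},0],\qquad\ind b\in[0,\tfrac3{20}],\qquad\ind\mu\in[-1,0],\\
\ind\lambda\in[\tfrac12,1],\qquad\ind\nu\in[0,1].
\end{gathered}
\end{equation}
In particular these functions change at most by a factor $2$ when $\rho$ is halved. Moreover $b\leq Cd_0^2$, so that $\mu\leq2$ on $[d_0/2,d_0]$, and
\begin{equation}\label{rel}
\mu\lambda=\frac\rho\lambda=Q\nu=\sqrt{\rho+b^2}\leq C\sqrt{d_0},\qquad\frac{\eps}{Q^2}\leq C\sqrt\nu,\qquad\frac\lambda{\sqrt\nu}\leq\frac14.
\end{equation}
The last two bounds follow from $\nu\geq b/Q$ and from $\lambda^2/\nu\leq Q\sqrt\rho\leq M\sqrt{d_0}$. From now on the functions \eqref{scales} are evaluated at $\rho=d(t)$ and regarded as functions of time, except where a distance is indicated as their argument or is the variable of integration.

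If $\xi$ is a minimum point of $|W(t)|$, we set
\begin{gather*}
x=\sigma-\xi,\qquad P=W'(t,\xi),\qquad q=|P|,\qquad\zeta=P/q,\\
\ell=d/q,\qquad\delta=\kappa/q^2,\qquad m=-\im\big(\overline\zeta\,v(t,\xi)\big).
\end{gather*}
Since $\re(\overline WW')=0$ at $\xi$, we have $W(t,\xi)=\pm iP\ell$. After changing $\sigma$ into $-\sigma$ if necessary, the sign is $+$ at $(t,\xi)=(0,0)$. When the sign is $+$ we have $m=-\partial_t|W|(t,\xi)$.

We say that $t\in[0,T)$ is a \emph{good time} if $d(t)\leq d_0$ and if $|W(t)|$ has a minimum point $\xi\in[-1/4,1/4]$ such that
\begin{enumerate}
\item[(B1)] $W(t,\xi)=iP\ell$ and $Q/2\leq q\leq2Q$;
\item[(B2)] $|W|\geq\min(|x|,1)/(10M)$ on $\Sigma$, $|\Psi_j-\Psi_k|\geq1/(2M)$ on $\Sigma$ for the other pairs, and $\sum_j\|\Psi_j'\|_{L^2}\leq2M$;
\item[(B3)] $D\leq K^4\mu\lambda^{-1/2}$;
\item[(B4)] $m\geq\mu/K$ and $|v_1(t,\xi)|+|v_2(t,\xi)|\leq K\mu$.
\end{enumerate}
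The time $t=0$ is good if $K\geq2M$. At a good time,
\begin{equation}\label{rel2}
\tfrac12\nu\lambda\leq\ell\leq2\nu\lambda,\qquad\delta+\eps q^{-2}\leq C\sqrt\nu,\qquad\mu/K\leq m\leq K\mu.
\end{equation}
The first lemma describes the filaments at a fixed time.

\begin{lemma}\label{lem:shape}
At a good time we have
\begin{gather}
|v_1|+|v_2|+|f|\lesssim\mu\Big(1+\frac{|x|}\lambda\Big)^{1/2},\qquad\sum_j\|v_j\|_{L^\infty}\lesssim\mu\lambda^{-1/2},\label{vpoint}\\
|W'-P|\leq\frac q2\quad\text{and}\quad|W|\geq\frac q2|x+i\ell|\qquad\text{for }|x|\leq\lambda\nu^{-1/2}.\label{lower}
\end{gather}
For $|x|\leq8\lambda$,
\begin{gather}
W=P(x+i\ell)\big(1+O(\sqrt\nu L)\big),\qquad W'=P\big(1+O(\sqrt\nu L)\big),\label{exp1}\\
W'=P\big(1-\delta\log(1+ix/\ell)+O(\nu L^2)\big).\label{exp2}
\end{gather}
Finally, $\xi$ is the only minimum point of $|W(t)|$, and $(|W|^2)''(t,\xi)>0$.
\end{lemma}

As $W$ is continuous in time with values in $C^2_b$, it follows that near a good time the minimum point $\xi(t)$ is unique and continuous. Consequently $d$ is $C^1$ there, with $\dot d=-m$.

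In the next three lemmas, $\mathcal J$ is an interval of good times containing $0$. They control the geometry, the energy of the velocities, and the velocities at the point $\xi$.

\begin{lemma}\label{lem:geom}
For $s\leq t$ in $\mathcal J$ and $j=1,2$,
\begin{gather}
|\xi(t)-\xi(s)|\lesssim\ell(s),\qquad\int_0^t\Big(D+\sum_k\|v_k\|_{L^\infty}\Big)dt'\lesssim d_0^{3/4},\label{drift}\\
|\Psi_j(t,\sigma)-\Psi_j(s,\sigma)|\lesssim d(s)\Big(1+\frac{|\sigma-\xi(s)|}{\lambda(s)}\Big)^{1/2},\label{incr}\\
|q(t)/Q(t)-1|+|\zeta(t)-\zeta(0)|\lesssim d_0^{3/8},\label{slope}\\
|W(t,\sigma)|\geq\min(|\sigma-\xi(t)|,1)/(5M).\label{cone}
\end{gather}
The function $Z=\Gamma_1a_1\Psi_1+\Gamma_2a_2\Psi_2$ satisfies $|Z'(t,\xi(t))-Z'(0,0)|\lesssim1$. If $\mathcal J=[0,T)$ and $d\to0$ as $t\to T$, then $q/Q\to1$ and $\zeta$ has a limit $\zeta_*$.
\end{lemma}

\begin{lemma}\label{lem:energy}
On $\mathcal J$ we have $D\leq CK^{7/2}\mu\lambda^{-1/2}$.
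\end{lemma}

\begin{lemma}\label{lem:volterra}
Let $\beta_1=\Gamma_2/\sqrt{a_1}$ and $\beta_2=-\Gamma_1/\sqrt{a_2}$. For $t\in\mathcal J$ and $j=1,2$,
\begin{equation}\label{velocity}
\begin{split}
v_j(t,\xi(t))=v_j(0,0)&+(1-i)\frac{\beta_j}\beta\int_0^t\Big(\zeta\,\frac{Q^3}{q^3}\,\frac{bm}d\Big)(s)\frac{ds}{\sqrt{t-s}}\\
&+O\big(d_0^{1/16}+b(t)^{1/8}\mu(t)\big).
\end{split}
\end{equation}
\end{lemma}

The proofs of these lemmas are given in Section \ref{sec:est}.

\subsection{Proof of Proposition \ref{prop}}\mbox{}

\medskip
\textbullet\ \textbf{Closing the bootstrap.}
Since $\beta_1-\beta_2=\beta$, we deduce from \eqref{velocity} and \eqref{slope} that on $\mathcal J$
\begin{equation}\label{volterra}
m(t)=m(0)+\int_0^t\big(1+e(t,s)\big)\frac{bm}d(s)\frac{ds}{\sqrt{t-s}}+O\big(d_0^{1/16}+b^{1/8}\mu\big),
\end{equation}
where
$$1+e(t,s)=-\im\big((1-i)\overline{\zeta(t)}\zeta(s)\big)\frac{Q(s)^3}{q(s)^3}=1+O(d_0^{3/8}).$$
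Let $J(t)$ be the integral in \eqref{volterra} with $e$ replaced by $0$. As $d$ is decreasing, we may regard $m$ as a function of the distance. With $d=d(t)$ and $d(s)=yd$ we get
\begin{equation}\label{J}
\frac{J}{\mu}=\int_1^{d_0/d}H(d,y)\,dy,\qquad H(d,y)=\frac{b(yd)}{y\,\mu(d)}\Big(\int_d^{yd}\frac{d\rho}{m(\rho)}\Big)^{-1/2}.
\end{equation}
For $\rho\geq d$ we have $m(\rho)\leq K\mu(d)$. Also $b(d)^2\leq d\,\mu(d)$. Hence, by \eqref{index},
\begin{equation}\label{dom}
H(d,y)\leq\sqrt K\,y^{-17/20}(y-1)^{-1/2},
\end{equation}
which is integrable on $(1,\infty)$. Thus $J\leq C\sqrt K\mu$.

If $d\leq d_0/2$, then $m(\rho)\geq\mu(d)/(2K)$ on $[d,2d]$. For $1<y\leq2$ this gives
$$H(d,y)\geq\frac1{2\sqrt{2K}}\,\frac{b}{\sqrt{d\mu}}=\frac1{2\sqrt{2K}}\Big(1-\frac1\mu\Big)^{1/2}\geq\frac1{3\sqrt K}\Big(1-\frac1\mu\Big).$$
If $d>d_0/2$, then $\mu\leq2$. In both cases $J\geq(\mu-2)/(3\sqrt K)$. Recall that $m(0)\geq1/M$ and that $b\leq Cd_0^2$. For $K\geq M^2$ and $d_M$ small, \eqref{velocity} and \eqref{volterra} therefore yield
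$$m\geq\frac\mu{7\sqrt K},\qquad|v_1(t,\xi)|+|v_2(t,\xi)|\leq C\sqrt K\mu.$$
We now fix $K$ so large that these bounds and Lemma \ref{lem:energy} improve (B3) and (B4) by a factor $2$. For $d_M$ small, Lemma \ref{lem:geom} strictly improves the inequalities in (B1) and (B2), as well as the bound $|\xi|\leq1/4$. Since $\dot d<0$, it follows by continuity that an interval $[0,T_1]$ of good times with $T_1<T$ can be extended. The set of good times is closed in $[0,T)$, so every time is good.

From $\dot d\leq-1/K$ we get $T\leq Kd_0$. The other pairs stay apart by (B2), hence $d\to0$ as $t\to T$. By \eqref{drift}, $\Psi(t)$ converges uniformly and $\xi(t)$ converges to some $\sigma_*=O(d_0)$. Passing to the limit in (B2) proves (i).

\medskip
\textbullet\ \textbf{The collision rate.}
As $d\to0$ we have $\mu\sim b^2/d\to\infty$ and $b\to0$. For fixed $y$ we also have $b(yd)/b(d)\to1$, and $e(t,s)\to0$ by Lemma \ref{lem:geom}. Let $m_-$ and $m_+$ be the lower and upper limits of $m/\mu$; both lie in $[1/K,K]$. For fixed $y>1$,
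$$\int_d^{yd}\frac{d\rho}{\mu(\rho)}\sim\frac{d^2(y^2-1)}{2b(d)^2},$$
and therefore
$$\frac{\sqrt{2m_-}}{y\sqrt{y^2-1}}\leq\liminf_{d\to0}H(d,y)\leq\limsup_{d\to0}H(d,y)\leq\frac{\sqrt{2m_+}}{y\sqrt{y^2-1}}.$$
We divide \eqref{volterra} by $\mu$ and apply Fatou's lemma in both directions, which is allowed by \eqref{dom}. Since $\int_1^\infty y^{-1}(y^2-1)^{-1/2}dy=\pi/2$, we find $m_-\geq\pi\sqrt{m_-/2}$ and $m_+\leq\pi\sqrt{m_+/2}$. Hence $m/\mu\to\pi^2/2$, and
$$T-t=\int_0^d\frac{d\rho}{m(\rho)}\sim\frac2{\pi^2}\int_0^d\frac{\rho\,d\rho}{b(\rho)^2}\sim\frac{d^2}{\pi^2b(d)^2}.$$
In particular $\log(T-t)\sim2\log d$, so that $Q^2\sim\kappa|\log(T-t)|$. We conclude that
$$d\sim\pi b\sqrt{T-t}\sim\sqrt\eps\,c_*\frac{\sqrt{T-t}}{|\log(T-t)|^{3/2}},$$
which is (ii) for $\eps^{-1/2}\Psi$.

\medskip
\textbullet\ \textbf{The shape at the collision.}
Let $r=|\sigma-\sigma_*|>0$ be small and choose $s$ with $\lambda(s)=r$. As $r\to0$, both $d(s)$ and $\ell(s)$ are $o(r)$. Then \eqref{exp1}, \eqref{drift} and \eqref{incr} give $W(T,\sigma)\sim P(s)(\sigma-\sigma_*)$. Since $\lambda\sim d/b$, we have $\log d(s)\sim\log r$, so $P(s)\sim\zeta_*\sqrt{2\kappa\log(1/r)}$. This is (iii). Finally,
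$$\Psi_1'=\frac{Z'+\Gamma_2a_2W'}{\Gamma_1a_1+\Gamma_2a_2},\qquad\Psi_2'=\frac{Z'-\Gamma_1a_1W'}{\Gamma_1a_1+\Gamma_2a_2}.$$
At $\xi(t)$ the slope $Z'$ stays bounded, while $W'=q\zeta$ with $q\to\infty$ and $\zeta\to\zeta_*$. This proves (iv). \qed

\subsection{Proof of Theorem \ref{thm:main} completed}
We may assume $\sigma_0=0$. Let $w=\Phi_1-\Phi_2$ be the difference of the free evolutions, and let $P_0$ and $V_0$ be the values of $w'$ and $\partial_tw$ at $(T_0,0)$. They are linearly independent over $\R$. If $\Sigma=\R$, the differences $\Phi_j-\Phi_k$ tend to nonzero constants at infinity, uniformly on $[0,T_0]$. Since the crossing is simple, there is thus $c>0$ such that
$$|w(T_0-\tau,\sigma)|\geq c\min(\tau+|\sigma|,1)\qquad\text{for }0\leq\tau\leq T_0,\ \sigma\in\Sigma,$$
and such that the other differences have modulus at least $c$ on $[0,T_0]\times\Sigma$.

Let $\tau>0$ be small. If $(\Psi(0),\eps)$ is close enough to $(\Phi,0)$, depending on $\tau$, then the solution of \eqref{KMDe} exists up to time $T_0-\tau$, and at that time each $(\Psi_j,\partial_t\Psi_j)$ is within $\tau^2$ of its free counterpart in $X^3\times X^1$. At that time $|W|\geq\frac c2\min(\tau+|\sigma|,1)$, while $|W|\leq C\tau$ at $\sigma=0$, with $C$ depending only on $\Phi$. Hence $|W|$ attains its minimum $d_0\in[c\tau/2,C\tau]$ at a point $\xi$ with $|\xi|\leq C\tau$, and $|W|\geq C^{-1}\min(|\sigma-\xi|,1)$. At this point, as $\tau\to0$,
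$$W=P_0\xi-\tau V_0+o(\tau),\qquad W'=P_0+o(1),\qquad v=V_0+o(1).$$
Since $W$ is orthogonal to $W'$ there,
$$d_0\,\partial_t|W|=\frac{\im(\overline{W'}W)\im(\overline{W'}v)}{|W'|^2}=-\tau\Big(\frac{(\im\overline{P_0}V_0)^2}{|P_0|^2}+o(1)\Big).$$
After moving the origin to $(T_0-\tau,\xi)$, the assumptions (H1)--(H3) therefore hold with $M$ independent of $\tau$. We fix $\tau$ small in terms of $M$ and $\eta$. Then we choose $\mathcal U$ small and $A_0$ large, so that the above holds and $\eps\leq d_0$. Proposition \ref{prop} gives the theorem. \qed

\section{Proof of Theorem \ref{thm:generic} and of the corollaries}\label{sec:generic}

\subsection{Proof of Theorem \ref{thm:generic}}
Let $\mathcal S\subset\mathcal O$ be the set of data having a simple crossing.

\begin{lemma}\label{lem:sard}
The set $\mathcal S$ is open. Every $\Phi\in\mathcal O$ with $\Tl(\Phi)<\infty$ is a limit of elements of $\mathcal S$, which for $\Sigma=\R$ have the same values at infinity as $\Phi$.
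\end{lemma}

\begin{proof}
The free evolution depends continuously on $\Phi$ in the $C^1$ norm. On a bounded time interval, the zeros of the differences stay in a compact set, locally uniformly in $\Phi$. By the inverse function theorem, a nondegenerate zero persists and remains locally unique under small perturbations. Hence $\mathcal S$ is open.

Assume now that $\Phi_j-\Phi_k$ vanishes at $(t_1,\sigma_1)$, with $t_1>0$. We make three arbitrarily small perturbations. First we add to $\Phi_j$ a free wave whose value at time $t_1$ is a test function vanishing at $\sigma_1$. Its first and second derivatives at $\sigma_1$ are at our disposal, so we can make this zero nondegenerate. It then survives the next two steps.

Secondly, let $G_j=e^{ia_jt\partial_\sigma^2}e^{-\sigma^2}$ if $\Sigma=\R$, and $G_j=1$ otherwise. These functions never vanish. We replace each $\Phi_j$ by $\Phi_j+c_jG_j$, with $c_j\in\C$. The zeros of the new difference of indices $j,k$ are all nondegenerate if $-c_j$ is a regular value of $(\Phi_j-\Phi_k-c_kG_k)/G_j$, which is a $C^1$ map between surfaces. By the theorems of Sard and Fubini, this holds for all pairs, for almost every $(c_1,\dots,c_N)$.

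At the first intersection time $t_2$ there are now finitely many zeros, which we label by $(j,k,\sigma)$. Finally we add $\theta\varphi$, where $\theta$ is real and $\varphi$ is a free wave such that $\varphi(t_2)$ is an $N$-tuple of test functions. With $w=\Phi_j-\Phi_k$, the time of the zero $(j,k,\sigma)$ has the derivative
$$-\frac{\im\big(\overline{w'}(\varphi_j-\varphi_k)\big)}{\im(\overline{w'}\partial_tw)}(t_2,\sigma)$$
at $\theta=0$. Distinct labels give distinct linear forms in $\varphi$. If $\varphi$ avoids finitely many hyperplanes and $\theta\neq0$ is small, these zeros occur at distinct times. The earliest one is a simple crossing.
\end{proof}

Let $\mathcal G$ be the union of $\mathcal S$ and of the interior of $\{\Tl=\infty\}$. It is open and dense by Lemma \ref{lem:sard}. For $\Phi\in\mathcal S$ we apply Theorem \ref{thm:main}. If $\Tl(\Phi)=\infty$, the lifespan for \eqref{KMDe} tends to infinity as $\eps\to0$, by continuous dependence. \qed

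\subsection{Proof of Corollaries \ref{cor:open} and \ref{cor:small}}
In Corollary \ref{cor:open} two circulations have the same sign, so we may assume $\Gamma_1,\Gamma_2>0$. Let $\Phi_1^*$ be a smooth complex function which equals $1$ outside $I$, equals $\sigma+\sigma^2$ near $0$, and vanishes only at $0$. Let $\Phi_2^*=0$, and let the other $\Phi_j^*$ be large distinct constants. The only intersection is nondegenerate, since $w'=1$ and $\partial_tw=2ia_1$ there. Running the free evolution backwards for a short time gives a datum with a simple crossing. We conclude by Theorem \ref{thm:main} and by the density of test functions in $H^3$.

For Corollary \ref{cor:small}, take $\varphi\in C_c^\infty(\R)$ with $\varphi(0)=z_2-z_1$. Set $\Phi_1=z_1+e^{-ia_1t_1\partial_\sigma^2}\varphi$ and $\Phi_j=z_j$ for $j\geq2$. For $t_1$ large, the dispersion estimate gives $\Phi\in\mathcal O$ and $\|\Phi_1-z_1\|_{L^\infty}<\eta/2$, while $\Tl(\Phi)\leq t_1$. By Lemma \ref{lem:sard}, after a small perturbation we have $\Phi\in\mathcal S$ and $\Phi_j-z_j\in C_c^\infty$. Let $\Psi$ be the solution of \eqref{KMD} with datum $A\Phi$. Then $A^{-1}\Psi(A^2t,A\sigma)$ solves \eqref{KMD} with datum $\Phi(A\sigma)$, and for large $A$ it collides at a time $O(A^{-2})$. It remains to note that $\|\Phi_j(A\,\cdot)-z_j\|_{H^s}=O(A^{s-1/2})$. \qed

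\section{Estimates near the collision and the proofs of Lemmas \ref{lem:shape}--\ref{lem:volterra}}\label{sec:est}

We use the relations \eqref{index}, \eqref{rel} and \eqref{rel2} throughout.

\subsection{Estimates at a fixed time}

\begin{proof}[Proof of Lemma \ref{lem:shape}]
The first bound in \eqref{vpoint} follows from (B2)--(B4) and from $|v_j-v_j(\xi)|\leq D|x|^{1/2}$. For the second one, let $\phi$ be a fixed test function of integral $1$. Then $\|v_j-\phi*v_j\|_{L^\infty}\leq CD$. By (B2),
\begin{equation}\label{crude}
|W|\geq C^{-1}(d+|x|)\quad\text{on }I,
\end{equation}
and $|W|\geq C^{-1}$ outside $I$. Convolving \eqref{KMDe} with $\phi$, we get
$$\|\phi*v_j\|_{L^\infty}\leq C\|\Psi_j'\|_{L^2}+C+C\int_I\frac{d\sigma}{|W|}\leq C\log\frac1d\leq Cd^{-1/4}\leq C\lambda^{-1/2}.$$

Next, consider the largest interval around $x=0$, contained in $|x|\leq\lambda\nu^{-1/2}$, on which $|W'-P|\leq q/2$. There $|W-P(x+i\ell)|\leq q|x|/2$, so that $|W|\geq q|x+i\ell|/2$. Integrating \eqref{ODE}, we obtain
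$$|W'-P|\lesssim q\delta\log\Big(2+\frac{|x|}\ell\Big)+\mu\lambda\Big(1+\frac{|x|}\lambda\Big)^{3/2}\lesssim q\sqrt\nu L+q\nu\Big(1+\frac{|x|}\lambda\Big)^{3/2}.$$
The right-hand side is $O(q\nu^{1/4})$, so \eqref{lower} follows by continuity. For $|x|\leq8\lambda$ it is $O(q\sqrt\nu L)$, which gives \eqref{exp1}. Inserting \eqref{exp1} in \eqref{ODE} and integrating again gives \eqref{exp2}, because $\kappa/\overline P=\delta P$ and $\int_0^x(y-i\ell)^{-1}dy=\log(1+ix/\ell)$.

Finally, for $|x|\leq\lambda$,
$$\tfrac12(|W|^2)''=|W'|^2-\kappa+\re(\overline Wf)=q^2\big(1+O(\sqrt\nu L)\big)>0,$$
whereas $|W|\geq\lambda/(10M)\geq2d$ for $|x|\geq\lambda$.
\end{proof}

We also need some bounds on the singular potential $\eps W^{-2}$. Its $L^1$ norm can be much larger than $1/\lambda$, but a cancellation brings its integral down to this size.

\begin{lemma}
At a good time we have, for $n=2,3$ and $\ell\leq r\leq\lambda$,
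\begin{gather}
\eps\int_I\frac{|x|^{1/2}}{|W|^2}\,d\sigma\leq\frac C{\sqrt\lambda},\qquad\eps\Big|\int\frac\chi{W^n}\,d\sigma\Big|\leq\frac C{\lambda\,d^{n-2}},\label{pot}\\
\eps\int_{I\cap\{|x|\geq r\}}\frac{|v|}{|W|^2}\,d\sigma\lesssim\sqrt\nu\,\frac\mu r+\nu^{1/4}\frac\mu\lambda.\label{tail}
\end{gather}
\end{lemma}

\begin{proof}
In both integrals of \eqref{pot}, the region $|x|\geq\lambda$ is controlled by \eqref{crude}. By \eqref{lower}, the region $|x|\leq\lambda$ contributes at most $C\eps q^{-2}\ell^{-1/2}\leq C\lambda^{-1/2}$ to the first one. In this region $\chi=1$, and
$$(n-1)\int_{-\lambda}^\lambda\frac{dx}{W^n}=-\Big[\frac1{W^{n-1}W'}\Big]_{-\lambda}^\lambda-\int_{-\lambda}^\lambda\frac{W''}{W^{n-1}W'^2}\,dx.$$
We multiply by $\eps$ and use \eqref{ODE}, \eqref{vpoint}, \eqref{lower} and $|W|\geq d$. The result is bounded by
$$d^{2-n}\frac\eps{q^2}\Big(\frac C\lambda+\frac{C\delta}\ell+O\Big(\frac{\mu L}q\Big)\Big)\leq\frac{d^{2-n}}\lambda\big(C+O(\nu^{3/2}L)\big).$$
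This proves \eqref{pot}. For \eqref{tail} we use \eqref{vpoint}, together with \eqref{lower} when $|x|\leq\lambda\nu^{-1/2}$ and with \eqref{crude} when $|x|\geq\lambda\nu^{-1/2}$. These two regions give the two terms.
\end{proof}

\subsection{Proof of Lemma \ref{lem:geom}}
Time integrals on $\mathcal J$ are estimated by the change of variable $\rho=d(s)$, for which $|ds|\leq K\lambda^2\,|d\rho|/\rho$. Since $1/\mu$ and $\rho\mu$ are nondecreasing in $\rho$, we have for $s\leq t$
\begin{equation}\label{time}
\frac{\lambda(s)^2}{2K}\Big(1-\frac{d(t)}{d(s)}\Big)\leq t-s\leq K\lambda(s)^2\Big(1-\frac{d(t)}{d(s)}\Big).
\end{equation}
Since $\ind(\rho\lambda^{-1/2})\geq1/2$, we also have
\begin{equation}\label{int}
\int_s^t\mu\lambda^{-1/2}\,dt'\lesssim d(s)\lambda(s)^{-1/2}\lesssim d_0^{3/4}.
\end{equation}
With (B3) and \eqref{vpoint}, this proves the second bound in \eqref{drift}.

\medskip
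\textbullet\ \textbf{The center.}
Assume first that $d(t)\geq d(s)/2$, so that all scales are comparable on $[s,t]$. As long as $\xi$ stays within $\lambda(s)$ of $\xi(s)$, \eqref{vpoint} and \eqref{time} give $|W(t,\xi(s))|\lesssim d+\mu\lambda^2\lesssim d$. By \eqref{lower} at time $t$, this forces $|\xi(t)-\xi(s)|\lesssim\ell(s)$. This is much smaller than $\lambda(s)$, so the restriction on $\xi$ is removed by continuity. The general case follows by summing over successive halvings of $d$, as $\ind(\rho/Q)\geq1$. Thus \eqref{drift} holds. Consequently, for $t'\geq s$ and $j=1,2$,
$$|v_j(t',\sigma)|\lesssim(\mu\lambda^{-1/2})(t')\,\big(\lambda(s)+|\sigma-\xi(s)|\big)^{1/2},$$
and \eqref{incr} follows from \eqref{int}.

\medskip
\textbullet\ \textbf{The lower bound.}
Let $r=|\sigma-\xi(t)|$. If $r\leq\lambda(t)$, then \eqref{cone} follows from \eqref{lower}, since $q\geq1/(2M)$. If $r\geq1$, it follows from (H2) and \eqref{drift}. Otherwise, choose $s\in[0,t]$ with $\lambda(s)=\min(r,\lambda(0))$. Then $|\sigma-\xi(s)|=r(1+O(\sqrt{d_0}))$. By \eqref{lower} if $s>0$, and by (H2) if $s=0$, we have $|W(s,\sigma)|\geq\min(|\sigma-\xi(s)|,1)/(4M)$. On the other hand, \eqref{incr} gives
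$$|W(t,\sigma)-W(s,\sigma)|\lesssim r\,d(s)/\lambda(s)\lesssim r\sqrt{d_0}.$$
This proves \eqref{cone}.

\medskip
\textbullet\ \textbf{The slope.}
Let again $d(t)\geq d(s)/2$, and set $\Lambda=\lambda(s)$. For $t'\in\{s,t\}$ we average \eqref{exp2} over the points $\sigma=\xi(s)+\Lambda y$, $1\leq y\leq2$. At these points
$$\log(1+ix/\ell(t'))=\log(iy\Lambda/\ell(t'))+O(\nu)$$
by \eqref{drift}. With $c_1=\int_1^2\log(iy)\,dy$ we obtain
\begin{multline*}
\frac{W(t',\xi(s)+2\Lambda)-W(t',\xi(s)+\Lambda)}\Lambda\\
=P(t')\Big(1-\delta(t')\Big(\log\frac\Lambda{\ell(t')}+c_1\Big)+O(\nu L^2)\Big).
\end{multline*}
By \eqref{incr}, the values of the left-hand side at $s$ and $t$ differ by $O(d/\lambda)=O(q\nu)$. This shows first that $P(t)/P(s)=1+O(\sqrt\nu L)$. Hence $\delta(t)=\delta(s)+O(\nu L)$ and $\log(\ell(s)/\ell(t))=\log(d(s)/d(t))+O(\sqrt\nu L)$. Comparing the two values once more, we get
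$$\frac{P(t)}{P(s)}=1+\delta(s)\log\frac{d(s)}{d(t)}+O(\nu L^2).$$
Taking the modulus and the argument, and recalling the definition of $Q$, we find
\begin{equation}\label{step}
\big|(q^2-Q^2)(t)-(q^2-Q^2)(s)\big|\lesssim Q^2\nu^{3/4},\qquad|\zeta(t)-\zeta(s)|\lesssim\nu^{3/4}.
\end{equation}
For $\rho_n=2^{-n}d_0$ we have $Q(\rho_n)^2\geq C^{-1}(1+\eps n)$. Thus $\nu(\rho_n)\leq C\sqrt{\rho_n}+C\eps^2(1+\eps n)^{-2}$, and
$$\sum_{n\geq0}\nu(\rho_n)^{3/4}\leq C\big(d_0^{3/8}+\eps^{1/2}\big)\leq Cd_0^{3/8}.$$
Since $q=Q$ at $t=0$, summing \eqref{step} gives
$$\Big|\frac{q(t)^2}{Q(t)^2}-1\Big|\lesssim\sum_{\rho_n\geq d(t)}\frac{Q(\rho_n)^2}{Q(t)^2}\,\nu(\rho_n)^{3/4}.$$
Each ratio in the sum is at most $1$ and tends to $0$ as $d(t)\to0$. This proves the assertions on $q/Q$. Those on $\zeta$ follow by summing the second bound in \eqref{step}.

Finally, the singular terms cancel in the equation for $Z$, which reads $Z''=-i(\Gamma_1v_1+\Gamma_2v_2)+O(1)$. So $Z'=Z'(\xi)+O(\mu\lambda)$ for $|x|\leq8\lambda$. The same averaging shows that $Z'(t,\xi(t))$ varies by $O(\mu\lambda)$ while $d$ is halved. We conclude because $(\mu\lambda)(\rho_n)\leq\sqrt{\rho_n}+C\eps^2(1+\eps n)^{-3/2}$ has a bounded sum. \qed

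\subsection{Proof of Lemma \ref{lem:energy}}
Differentiating \eqref{KMDe} in time, we get
\begin{equation}\label{lin}
i\partial_tv_j+a_jv_j''=\eps\sum_{k\neq j}\Gamma_k\frac{\overline v_j-\overline v_k}{(\overline\Psi_j-\overline\Psi_k)^2}=S_j+F_j,
\end{equation}
where the singular parts are defined by
$$S_1=\eps\Gamma_2\,\chi\,\overline v/\overline W^2,\qquad S_2=-\eps\Gamma_1\,\chi\,\overline v/\overline W^2,\qquad S_j=0\quad(j\geq3).$$
The denominators that occur in the remainders $F_j$ are bounded from below. By (B2), (B3), \eqref{vpoint}, \eqref{crude} and \eqref{pot},
\begin{equation}\label{SF}
\|F_j\|_{L^\infty}+\|F_j'\|_{L^2}\lesssim\eps\mu\lambda^{-1/2},\qquad\|S_j\|_{L^1}\lesssim\frac\mu d+\frac\mu\lambda\lesssim\lambda^{-2}.
\end{equation}
We introduce the energy
$$E=\sum_j\Gamma_ja_j\|v_j'\|_{L^2}^2+\eps\Gamma_1\Gamma_2\re\int\chi\frac{v^2}{W^2}\,d\sigma.$$
Note that $\Gamma_ja_j=\alpha_j\Gamma_j^2>0$ for every $j$. Setting $Y_j=-a_jv_j''+S_j$, we have $\partial_tv_j=-i(Y_j+F_j)$. When we differentiate $E$, the terms $\re\int i|Y_j|^2$ vanish, and there remains
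\begin{equation}\label{dE}
\dot E=-2\eps\Gamma_1\Gamma_2\re\int\chi\frac{v^3}{W^3}\,d\sigma-2\sum_j\Gamma_j\im\int\big(a_jv_j'\overline{F_j'}+S_j\overline{F_j}\big)\,d\sigma.
\end{equation}
This computation is legitimate for $X^5$ solutions. The integrated identity extends to $X^3$ solutions by approximation of the data.

Write $v=v(\xi)+\tilde v$, so that $|\tilde v|\leq D|x|^{1/2}$. By \eqref{crude} and Hardy's inequality,
$$\int_I\frac{|\tilde v|^2}{|W|^2}\,d\sigma\leq CD^2,\qquad\sup_I\frac{|\tilde v|}{|W|}\leq\frac{CD}{\sqrt d}\lesssim\frac\mu d=\lambda^{-2},$$
where we used $d\leq\lambda$. For $n=2,3$ we have $|v^n-v(\xi)^n|\leq C|v(\xi)|^{n-1}|\tilde v|+C|\tilde v|^n$. Hence \eqref{pot}, (B3) and (B4) give, for $d_M$ small,
\begin{align*}
\eps\Big|\int\chi\frac{v^n}{W^n}\,d\sigma\Big|&\leq\frac C{d^{n-2}}\Big(\frac{(K\mu)^n}\lambda+\frac{(K\mu)^{n-1}D}{\sqrt\lambda}\Big)+O\big(\eps D^2\lambda^{4-2n}\big)\\
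&\leq CK^{n+3}\mu^2\lambda^{3-2n}.
\end{align*}
By \eqref{SF}, the last sum in \eqref{dE} is $O(\eps\mu^2\lambda^{-3})$. Therefore $|\dot E|\leq CK^6\mu^2\lambda^{-3}$. Since $\ind(\mu^2/\lambda)\leq-1/2$,
$$|E(t)-E(0)|\leq CK^7\int_{d(t)}^{d_0}\frac{\mu^2}\lambda\,\frac{d\rho}\rho\leq CK^7\frac{\mu(t)^2}{\lambda(t)}.$$
Using (H1) and the case $n=2$ at times $0$ and $t$, we obtain $D^2\leq CK^7\mu^2/\lambda$. \qed

\subsection{The effective point force}
Up to conjugation and constant factors, the total mass of the singular sources $S_1$ and $S_2$ is the function $g$ below. We compare it with an explicit function $g_0$:
$$g(t)=\eps\int\chi\frac v{W^2}\,d\sigma,\qquad g_0(t)=-2\pi i\,\eps\kappa\,\frac{\overline\zeta\,m}{q^3d}.$$
A pointwise comparison would require a bound on $\partial_tv$. We avoid this by averaging over short time intervals.

\begin{lemma}\label{lem:force}
On $\mathcal J$ we have $|g|+|g_0|\lesssim\mu/\lambda$. Let $h=\nu(t)^{2/3}\lambda(t)^2$ and assume that $[t,t+h]\subset\mathcal J$. Then
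$$\Big|\frac1h\int_t^{t+h}(g-g_0)\,ds\Big|\lesssim\Big(\nu^{1/8}\frac\mu\lambda\Big)(t).$$
\end{lemma}

\begin{proof}
The bound on $g$ follows from \eqref{pot} by writing $v=v(\xi)+\tilde v$. Also $|g_0|\lesssim\delta^2\mu/\ell\lesssim\mu/\lambda$.

We denote by $\langle\cdot\rangle$ the average over $[t,t+h]$. Outside such averages, quantities without an argument are taken at time $t$. For $s\in[t,t+h]$, \eqref{time} and \eqref{step} show that $d(s)/d$, $q(s)/q$ and $\zeta(s)/\zeta$ are all $1+O(\nu^{2/3})$. Moreover $|\xi(s)-\xi|\lesssim\ell$. We set
$$r=\nu^{1/3}\lambda,\qquad u=\langle v\rangle=\frac{W(t+h)-W(t)}h,\qquad u_0=u(\xi).$$
For $|x|\leq r$ we have $|v(s)|+|f(s)|\lesssim\mu$, hence $|W(s)-W|\lesssim\mu h=\nu^{2/3}d$. In this region, therefore,
\begin{equation}\label{freeze}
\Big\langle\frac v{W^2}\Big\rangle=\frac u{W^2}+O\Big(\frac{\nu^{2/3}\mu}{|W|^2}\Big),\qquad u=u_0+O\Big(\mu\frac{|x|^{1/2}}{\lambda^{1/2}}\Big),
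\end{equation}
the second estimate being a consequence of (B3). Now $\eps\int_{-r}^r|W|^{-2}dx\lesssim\nu^{-1/2}/\lambda$. The region $|x|\geq r$ is handled by \eqref{tail} at time $s$, with radius $r/2$. We get
\begin{equation}\label{gavg}
\langle g\rangle=\eps\int_{-r}^r\frac u{W^2}\,dx+O\Big(\nu^{1/6}\frac\mu\lambda\Big).
\end{equation}

Next we determine $u'$. Taking the difference quotient of \eqref{ODE} and using \eqref{freeze} and \eqref{exp1}, we find for $|x|\leq r$
\begin{align*}
u''&=\kappa\,\overline{\Big\langle\frac v{W^2}\Big\rangle}+\frac{f(t+h)-f(t)}h\\
&=\frac{\kappa\,\overline u_0}{\overline P^2(x-i\ell)^2}+O\Big(\delta\mu\,\frac{\sqrt\nu L+(|x|/\lambda)^{1/2}}{x^2+\ell^2}+\frac\mu h\Big).
\end{align*}
The $L^1(-r,r)$ norm of the error is $O\big((L+\nu^{-1/3})\mu/\lambda\big)=O(\mu/r)$. Integrating, we obtain
\begin{equation}\label{uprime}
u'=-\frac{\kappa\,\overline u_0}{\overline P^2(x-i\ell)}+O\Big(\frac\mu r\Big),\qquad|x|\leq r.
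\end{equation}
Here the constant of integration is indeed $O(\mu/r)$: since $|u|\lesssim\mu$, both $u'$ and the explicit term have mean value $O(\mu/r)$ on $[r/2,r]$.

An integration by parts and \eqref{ODE} give
$$\int_{-r}^r\frac u{W^2}=-\Big[\frac u{WW'}\Big]_{-r}^r-\int_{-r}^r\frac{uf}{WW'^2}+\int_{-r}^r\frac{u'}{WW'}+\kappa\int_{-r}^r\frac u{|W|^2W'^2}.$$
We multiply by $\eps$. The boundary term and the error in \eqref{uprime} contribute $O(\delta L\mu/r)=O(\nu^{1/6}L\mu/\lambda)$. The term containing $f$ contributes $O(\delta L\mu^2/q)=O(\nu\mu/\lambda)$. In the two remaining terms we use \eqref{exp1}, \eqref{freeze} and
$$\int_{-r}^r\frac{dx}{x^2+\ell^2}=\frac\pi\ell\big(1+O(\nu^{2/3})\big).$$
The resulting errors are $O(\sqrt\nu L\,\delta^2\mu/\ell)=O(\sqrt\nu L\mu/\lambda)$. With \eqref{gavg} we arrive at
\begin{align*}
\langle g\rangle&=\frac{\pi\eps\kappa}\ell\Big(-\frac{\overline u_0}{q^4}+\frac{u_0}{q^2P^2}\Big)+O\Big(\nu^{1/8}\frac\mu\lambda\Big)\\
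&=\frac{2\pi i\,\eps\kappa\,\overline\zeta}{q^3d}\,\im(\overline\zeta u_0)+O\Big(\nu^{1/8}\frac\mu\lambda\Big).
\end{align*}
Finally, $|v(s,\xi)-v(s,\xi(s))|\lesssim D(s)\sqrt\ell\lesssim\sqrt\nu\mu$. Hence $\im(\overline\zeta u_0)=-\langle m\rangle+O(\sqrt\nu\mu)$, and the main term equals $\langle g_0\rangle+O(\sqrt\nu\mu/\lambda)$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:volterra}}
Fix $t\in\mathcal J$. In the integrals below the scales are taken at time $s$. We shall bound the errors by
$$\mathcal R=\int_0^t\nu^{1/8}\frac\mu\lambda\Big(\frac{\lambda^2}{t-s}\Big)^{3/8}\frac{ds}{\sqrt{t-s}}.$$
Note that $\lambda^2/(t-s)\geq1/K$ by \eqref{time}. We have
\begin{equation}\label{numu}
\nu^{1/8}\mu\leq C\frac{(\rho+b^2)^{17/16}}\rho\leq C\Big(\rho^{1/16}+\frac{b^{17/8}}\rho\Big),
\end{equation}
and $\ind(b^{17/8}/\rho)\leq-1/2$. Hence, by \eqref{time},
\begin{equation}\label{R}
\mathcal R\lesssim\int_{d(t)}^{d_0}\nu^{1/8}\mu\,\Big(1-\frac{d(t)}\rho\Big)^{-7/8}\frac{d\rho}\rho\lesssim d_0^{1/16}+b(t)^{1/8}\mu(t).
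\end{equation}

For $j=1,2$ we regard $\chi v_j$ as a function on $\R$, also in the periodic case. By \eqref{lin} it solves
$$i\partial_t(\chi v_j)+a_j(\chi v_j)''=S_j+B_j,$$
where $B_j$ is the sum of $a_j(2\chi'v_j'+\chi''v_j)$ and of $\chi$ times the interactions with the filaments $k\geq3$. By (B2), (B3), \eqref{vpoint} and \eqref{rel},
$$\|B_j\|_{L^1}\lesssim\mu\lambda^{-1/2}\leq\nu^{1/4}\mu/\lambda.$$
Duhamel's formula gives
\begin{equation}\label{duhamel}
\begin{split}
v_j(t,\xi(t))={}&\big[e^{ia_jt\partial_\sigma^2}(\chi v_j(0))\big](\xi(t))\\
&-\frac{ie^{-i\pi/4}}{\sqrt{4\pi a_j}}\int_0^t\!\!\int_Ie^{i\frac{(\xi(t)-\sigma)^2}{4a_j(t-s)}}(S_j+B_j)(s,\sigma)\,\frac{d\sigma\,ds}{\sqrt{t-s}}.
\end{split}
\end{equation}
We have $\|e^{ia_jt\partial_\sigma^2}\varphi-\varphi\|_{L^\infty}\leq Ct^{1/4}\|\varphi'\|_{L^2}$, by the Cauchy--Schwarz inequality in Fourier variables. Since $t+|\xi(t)|\lesssim d_0$, the first term in \eqref{duhamel} equals $v_j(0,0)+O(d_0^{1/4})$. The contribution of $B_j$ is $O(\mathcal R)$.

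\medskip
\textbullet\ \textbf{Removing the phase.}
With $x=\sigma-\xi(s)$, \eqref{drift} shows that the exponential in \eqref{duhamel} differs from $1$ by $O\big(\min(1,(x^2+\ell^2)/(t-s))\big)$. For $|x|\geq\lambda$ we use \eqref{tail}. For $|x|\leq\lambda$ we use $\min(1,y)\leq y^{3/8}$ and \eqref{lower}. This gives
\begin{align*}
\int_I|S_j|\min\Big(1,\frac{x^2+\ell^2}{t-s}\Big)d\sigma&\lesssim\nu^{1/4}\frac\mu\lambda+\frac{\delta\mu}{(t-s)^{3/8}}\int_\R\frac{dx}{(x^2+\ell^2)^{5/8}}\\
&\lesssim\nu^{1/4}\frac\mu\lambda\Big(\frac{\lambda^2}{t-s}\Big)^{3/8}.
\end{align*}
So the exponential can be replaced by $1$ at the cost of $O(\mathcal R)$. As $\int S_j\,d\sigma=\sqrt{a_j}\,\beta_j\,\overline g$, we get
\begin{equation}\label{almost}
v_j(t,\xi(t))=v_j(0,0)-\frac{ie^{-i\pi/4}\beta_j}{2\sqrt\pi}\int_0^t\frac{\overline{g(s)}}{\sqrt{t-s}}\,ds+O\big(d_0^{1/4}+\mathcal R\big).
\end{equation}

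\medskip
\textbullet\ \textbf{Replacing $g$ by $g_0$.}
Set $s_0=0$ and $s_{n+1}=s_n+(\nu^{2/3}\lambda^2)(s_n)$. We stop at the first index $n_*$ for which $t-s_{n_*}<(\nu^{1/3}\lambda^2)(s_{n_*})$. By \eqref{time}, the scales vary by bounded factors on each $[s_n,s_{n+1}]$ with $n<n_*$, and on $[s_{n_*},t]$. For $n<n_*$ and $s\in[s_n,s_{n+1}]$ we have
$$(t-s)^{-1/2}=(t-s_n)^{-1/2}\big(1+O(\nu^{1/3})\big).$$
The two assertions of Lemma \ref{lem:force} then give
$$\Big|\int_{s_n}^{s_{n+1}}\frac{g-g_0}{\sqrt{t-s}}\,ds\Big|\lesssim\int_{s_n}^{s_{n+1}}\nu^{1/8}\frac\mu\lambda\,\frac{ds}{\sqrt{t-s}},$$
and the sum over $n<n_*$ is $O(\mathcal R)$. By the pointwise bound in Lemma \ref{lem:force}, the last interval $[s_{n_*},t]$ contributes $O\big((\nu^{1/6}\mu)(t)\big)$. In view of \eqref{numu}, this is controlled by the right-hand side of \eqref{R}.

We may thus replace $g$ by $g_0$ in \eqref{almost}. It remains to compute
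$$-\frac{ie^{-i\pi/4}\beta_j}{2\sqrt\pi}\,\overline{g_0}=\sqrt\pi\,e^{-i\pi/4}\beta_j\,\eps\kappa\,\frac{\zeta m}{q^3d}=(1-i)\frac{\beta_j}\beta\,\zeta\,\frac{Q^3}{q^3}\,\frac{bm}d,$$
and \eqref{velocity} follows. \qed

\end{document}
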